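\documentclass[leqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{Remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[A short proof of nodal lower bounds]{A short proof of nodal lower bounds on manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Ariturk's lower bounds for the nodal sets of Dirichlet and Neumann eigenfunctions.
It rests on Harnack's inequality, the interior gradient estimate, and the almost monotonicity of the doubling index.
One argument covers both boundary conditions in all dimensions, and it reaches the sharp exponent first obtained by Logunov.
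\end{abstract}

\maketitle

\section{Introduction}

Throughout this note, $(M,g)$ is a smooth compact $n$-dimensional Riemannian manifold with boundary.
Since components can be treated separately, we take $M$ to be connected.
We consider a real eigenfunction $\phi \not\equiv 0$ of the Laplace-Beltrami operator,
\[
	-\Delta \phi = \lam \phi, \qquad \lam \ge 1,
\]
with Dirichlet or Neumann boundary condition, and its interior nodal set
\[
	Z = \{ x \in M \setminus \partial M : \phi(x) = 0 \}.
\]
This set is empty exactly when $\phi$ is a first Dirichlet eigenfunction, a case which any lower bound must leave out.
Hausdorff measure of dimension $j$ is denoted by $\HH^j$.
We write $X \lesssim Y$ if $X \le CY$, where $C$ depends only on the manifold and on a fixed choice of coordinates.

\begin{Theorem}
\label{main}
If $\phi$ is a Dirichlet or Neumann eigenfunction and $Z$ is not empty, then
\[
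	\lam^{1/2} \lesssim \HH^{n-1}(Z).
\]
In particular, for every $n \ge 1$,
\begin{equation}
\label{Ar}
	\lam^{\frac{5-2n}{6}} \lesssim \HH^{n-1}(Z)
	\qquad \text{and} \qquad
	\lam^{\frac{3-n}{4}} \lesssim \HH^{n-1}(Z).
\end{equation}
\end{Theorem}

Ariturk \cite{A} proved the first bound in \eqref{Ar} for Neumann eigenfunctions, and for Dirichlet eigenfunctions when $n \le 3$.
He proved the second for Dirichlet eigenfunctions when $n \le 4$ and the boundary is strictly geodesically concave.
On closed manifolds, the second bound is due to Colding and Minicozzi \cite{CM}.
Ariturk's proof adapts the integral identities of Sogge and Zelditch \cite{SZ} and Hezari and Sogge \cite{HS}.
It relies on the structure theory of nodal sets of Hardt and Simon \cite{HaSi}, and on the $L^p$ estimates up to the boundary of Smith \cite{S}, Grieser \cite{G}, and Smith and Sogge \cite{SS}.

The exponent $1/2$ was obtained for real analytic manifolds by Donnelly and Fefferman \cite{DF}, and for smooth manifolds and large $\lam$ by Logunov \cite{L2}.
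Logunov's proof depends on a multiscale count of cubes with large doubling index, which comes from the simplex and hyperplane lemmas of \cite{L1}.
For harmonic functions on Euclidean space, Wang \cite[Appendix A]{W} recently replaced this count by estimates for a fractional moment of the logarithmic gradient.
That argument uses holomorphic extension, and it does not cover smooth metrics.

Thus only the proof of Theorem \ref{main} is new.
It needs no $L^p$ estimates, regularity of nodal sets, combinatorics, or complex analysis.
Its tools are three classical interior estimates, stated below as \eqref{harnack}, \eqref{grad}, and \eqref{mono}.
As in \cite{L2}, we pass to the harmonic function $e^{\sqrt{\lam}\, t} \phi(x)$ on $M \times \R$.
We then prove the following local bound, which was conjectured in Euclidean space by Nadirashvili and established in \cite{L2}.

\begin{Theorem}
\label{local}
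Fix normal coordinates about an interior point of a smooth Riemannian manifold of dimension $n+1$.
There are constants $r_0, c > 0$ such that, if $u$ is harmonic in the coordinate ball $B(0,10r_0)$, then
\[
	\HH^n \big( \{ u = 0 \} \cap B(z,r) \big) \ge c r^n
\]
whenever $u(z) = 0$ and $B(z,r) \subset B(0,r_0)$.
\end{Theorem}

We work in a ball where the density of the zero set is almost minimal, and we show that $u$ has bounded growth there.
This scheme is Logunov's \cite{L2}.
So are the ideas of starting from a maximum point near which the growth is controlled, and of approaching it along many parallel segments.
Wang \cite{W} uses the same scheme, together with a weighted maximum and an integral measuring the variation of $\log|u|$.
The new step here is Lemma \ref{walk}.
If $\log|u| \le k^2$, we move along the segments in steps of the very small length $4^{-k}$.
At that scale, monotonicity alone shows that a step across the zero set gains only $O(k)$, so there are no exceptional cubes to count.

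\section{Proofs}

We begin in the setting of Theorem \ref{local}, with $m = n+1$.
Take $r_0$ small, and dilate the coordinates so that $r_0$ becomes $4$.
Balls, distances, gradients, and measures are Euclidean, $B_r = B(0,r)$, and $|E|$ is the volume of $E$.
We may assume that $u$ is not identically zero in $B_{40}$.
By unique continuation \cite{GL}, it does not vanish identically on any ball, so we can define
\[
	v(x,r) = \log \sup_{B(x,r)} |u|,
	\qquad
	N(x,r) = v(x,2r) - v(x,r).
\]
The number $N(x,r) \ge 0$ is the doubling index.
Let $d(x)$ be the distance from $x$ to $\{u=0\}$, and let $\mu$ be the restriction of $\HH^n$ to $\{u=0\}$.

The following estimates hold whenever the balls involved have closure in $B_{40}$.
If $h$ is harmonic and nonnegative in $B(x,3r/2)$, then
\begin{equation}
\label{harnack}
	\sup_{B(x,r)} h \lesssim \inf_{B(x,r)} h.
\end{equation}
If $h$ is harmonic in $B(x,r)$, then
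\begin{equation}
\label{grad}
	r |\nabla h(x)| \lesssim \sup_{B(x,r)} |h|.
\end{equation}
Finally, the doubling index is almost monotone:
\begin{equation}
\label{mono}
	N(x,r) \lesssim N(x,\rho) + 1 \qquad \text{if } 4r < \rho.
\end{equation}
For the first two, see \cite[Chapters 6 and 8]{GT}.
The third expresses the frequency monotonicity of Garofalo and Lin \cite{GL}.
For this form of it, see \cite[Lemma 1.3]{L1} or \cite[Section 2.3]{LM}.
Applying \eqref{harnack} and \eqref{grad} to $|u|$ in a ball without zeros gives
\begin{equation}
\label{loggrad}
	\min(d,1) \, |\nabla u| \lesssim |u| \qquad \text{on } B_4.
\end{equation}

The first lemma is well known; compare \cite[Section 2.1]{LPS}.

\begin{Lemma}
\label{easy}
If $u(z)=0$ and $B(z,2r) \subset B_4$, then
\[
	e^{-nN(z,r)} r^n \lesssim \mu(B(z,2r)).
\]
\end{Lemma}

\begin{proof}
Normalize so that $\sup_{B(z,r)} |u| = 1$, and let $P = \sup_{B(z,3r/2)} u$.
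The function $P-u$ equals $P$ at $z$, so \eqref{harnack} gives $|u| \lesssim P$ on $B(z,r)$.
Hence $1 \lesssim P$, and the same reasoning applies to $-u$.
By \eqref{grad}, $|\nabla u| \lesssim e^{N(z,r)}/r$ on $B(z,7r/4)$.
So $B(z,2r)$ contains two balls of equal radius $\rho \gtrsim e^{-N(z,r)} r$, with $u>0$ on one and $u<0$ on the other.
Every segment joining them contains a zero.
Therefore the orthogonal projection of $\{u=0\} \cap B(z,2r)$ along the line through their centers contains an $n$-dimensional disc of radius $\rho$.
Projections do not increase $\HH^n$.
\end{proof}

In the next two lemmas we assume that, for some constant $A$,
\begin{equation}
\label{thin}
	u(0) = 0, \qquad \sup_{B_1} |u| = 1, \qquad
	\big| \{ x \in B_3 : d(x) < r \} \big| \le Ar \quad \text{for all } r>0.
\end{equation}

\begin{Lemma}
\label{walk}
Assume \eqref{thin}.
Let $0 < R \le 3$, let $k \ge 4$ be an integer, and suppose that $\log|u| \le k^2$ on $B_{R+2^{-k}}$.
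If $B(b,\delta) \subset B_R$ and $\delta \le 1/2$, then
\[
	\int_{B(b,\delta)} \log^+ |u| \,dx \lesssim Ak.
\]
\end{Lemma}

\begin{proof}
Let $r = 4^{-k}$ and $v^+ = \max(v,0)$.
For $x$ in $B_R$, put
\[
	f(x) = v^+(x,2r) - v^+(x,r),
\]
so that $0 \le f(x) \le N(x,r)$.
We bound $f$ in two ways.

First, $f \lesssim k$ everywhere.
Indeed, if $f(x) > 0$, then $v(x,8r) > 0$, and so
\[
	\sum_{j=3}^{k-1} N(x,2^j r) = v(x,2^{-k}) - v(x,8r) \le k^2.
\]
One of these $k-3$ terms is at most $4k$, and \eqref{mono} gives $N(x,r) \lesssim k$.

Second, $f(x) \lesssim r/d(x)$ if $d(x) \ge 4r$.
Indeed, $d(x) < 3$ because $u(0)=0$, so \eqref{loggrad} gives $|\nabla \log|u|| \lesssim 1/d(x)$ on $B(x,2r)$.

Use the first bound where $d < 4r$, and the second where $2^j r \le d < 2^{j+1} r$ for some $2 \le j \le 2k+1$.
These sets cover $B_R$, so by \eqref{thin},
\begin{equation}
\label{intf}
	\int_{B_R} f \,dx \lesssim k \cdot 4Ar + \sum_{j=2}^{2k+1} 2^{-j} \cdot 2^{j+1} A r \lesssim Akr.
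\end{equation}

Now let $y \in B_\delta$, and go from $y$ to $y+b$ in $J = 3/r$ equal steps.
Each step has length at most $r$, so a step starting at $x$ increases $v^+(\cdot,r)$ by at most $f(x)$.
Also $v^+(y,r) = 0$, since $B(y,r) \subset B_1$.
Therefore
\[
	\log^+ |u(y+b)| \le v^+(y+b,r) \le \sum_{j=0}^{J-1} f(y + jb/J).
\]
Integrate over $y \in B_\delta$.
Each ball $B(jb/J,\delta)$ lies in $B_R$, so by \eqref{intf} the integral is $\lesssim J \cdot Akr = 3Ak$.
\end{proof}

\begin{Lemma}
\label{growth}
Assume \eqref{thin}.
Then $N(0,1)$ is bounded by a constant depending only on $A$, $n$, and the constants in \eqref{harnack}, \eqref{grad}, and \eqref{mono}.
\end{Lemma}

\begin{proof}
Let $p = 12m^2$, and let $a$ maximize $(3-|x|)^p \log^+|u(x)|$ over the closure of $B_3$.
The maximum is at least $N(0,1)$, so we may assume that it exceeds $1$.
Put
\[
	T = \log|u(a)|, \qquad \eps = T^{-1/p}, \qquad \delta = \eps^{3m}.
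\]
Then $N(0,1) \le 3^p T$.
It suffices to bound $T$, and we may assume that $T$ is large in terms of the constants in the statement.
Since $\eps < 3-|a|$, the choice of $a$ gives
\begin{equation}
\label{upper}
	\log|u| \le (1-\tau/\eps)^{-p} \, T \qquad \text{on } B_{|a|+\tau}, \quad 0 < \tau < \eps.
\end{equation}

We first find a ball on which $|u|$ is large.
The volume of $B(a,\eps^2) \subset B_3$ is a constant times $\eps^{2m}$, which exceeds $2A\delta$.
By \eqref{thin}, this ball contains a point $b$ with $d(b) \ge 2\delta$.
We have $v(b,\eps^2) \ge T$, while $v(b,10\eps^2) \le (1-11\eps)^{-p}\, T$ by \eqref{upper}.
Thus $N(b,5\eps^2) \lesssim \eps T$.
Since $\eps T \ge 1$, it follows from \eqref{mono} that $N(b,r) \lesssim \eps T$ for all $r \le \eps^2$.
It takes $O(\log T)$ doublings to pass from radius $\delta$ to radius $\eps^2$, so
\[
	v(b,\delta) \ge T - C \eps T \log T \ge 3T/4.
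\]
As $u$ has no zeros in $B(b,2\delta)$, \eqref{harnack} shows that $\log|u| \ge T/2$ on $B(b,\delta)$.

Now apply Lemma \ref{walk} with $R = |a| + \eps/4$ and $k = \lceil (2^p T)^{1/2} \rceil$.
Its hypotheses follow from \eqref{upper} with $\tau = \eps/2$, because $2^{-k} \le \eps/4$ and $\eps^2 + \delta \le \eps/4$ for large $T$.
We obtain
\[
	T^{3/4} = T \delta^m \lesssim \int_{B(b,\delta)} \log^+|u| \,dx \lesssim A T^{1/2},
\]
which bounds $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let
\[
	F = \inf \big\{ r^{-n} \mu(B(z,r)) : u(z) = 0, \ B(z,r) \subset B_4 \big\}.
\]
We must show that $1 \lesssim F$.
For every ball in this definition, \eqref{mono} gives
\[
	N(z,r/2) \lesssim N(z,10) + 1 \le v(0,24) - v(0,6) + 1.
\]
So $F > 0$ by Lemma \ref{easy}, although this lower bound depends on $u$.

Next, if $B(y,4s) \subset B_4$ and $0 < r \le s/2$, we claim that
\begin{equation}
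\label{tube}
	F \, \big| \{ x \in B(y,3s) : d(x) < r \} \big| \lesssim r \, \mu(B(y,4s)).
\end{equation}
We may assume that the right side is finite.
For each $x$ in the set on the left, there is a zero $z$ with $B(z,r) \subset B(x,2r) \subset B(y,4s)$, so $\mu(B(x,2r)) \ge F r^n$.
On the other hand, Fubini's theorem gives
\[
	\int_{B(y,3s)} \mu(B(x,2r)) \,dx \le |B_{2r}| \, \mu(B(y,4s)).
\]
This proves \eqref{tube}.

If $F$ is infinite, we are done.
Otherwise, choose a zero $y$ and a ball $B(y,4s) \subset B_4$ with
\[
	\mu(B(y,4s)) \le 2F (4s)^n.
\]
Insert this in \eqref{tube} and cancel $F$.
It follows that the function
\[
	x \mapsto e^{-v(y,s)} u(y+sx)
\]
satisfies \eqref{thin} with $A$ depending only on $n$, the range $r > 1/2$ in \eqref{thin} being trivial.
Since $B(y,40s) \subset B_{40}$, the estimates \eqref{harnack}, \eqref{grad}, and \eqref{mono} hold with the same constants after this change of variables.
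Lemma \ref{growth} gives $N(y,s) \lesssim 1$, and then Lemma \ref{easy} gives
\[
	s^n \lesssim \mu(B(y,2s)) \le 2F(4s)^n. \qedhere
\]
\end{proof}

It remains to return to eigenfunctions.

\begin{proof}[Proof of Theorem \ref{main}]
Fix an interior point $q$ of $M$.
Normal coordinates about $q$, together with $t$, are normal coordinates on $M \times \R$ about $(q,0)$.
We apply the preceding results to the harmonic function
\[
	u(x,t) = e^{\sqrt{\lam}\, t} \phi(x).
\]
Differentiating in $t$ shows that $\lam^{1/2} |u| \lesssim |\nabla u|$.
By \eqref{loggrad}, there are constants $C$ and $\lam_0$ such that, for $\lam \ge \lam_0$,
\[
	d < C\lam^{-1/2} \le 1/2 \qquad \text{on } B_4.
\]
Take $y=0$, $s=1$, and $r = C\lam^{-1/2}$ in \eqref{tube}.
The set on the left is all of $B_3$, and $1 \lesssim F$ by Theorem \ref{local}.
Hence
\[
	\lam^{1/2} \lesssim \mu(B_4) \lesssim \HH^n(Z \times I) \lesssim \HH^{n-1}(Z),
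\]
where $I$ is a fixed bounded interval.
The last inequality holds because the product of $I$ with a ball of small radius $\rho$ can be covered by $O(1/\rho)$ balls of radius $2\rho$.

Only finitely many eigenvalues lie below $\lam_0$.
The corresponding eigenfunctions with $\sup|\phi| = 1$ and $Z \neq \emptyset$ form a compact subset $K$ of $C(M)$, namely the union of the unit spheres of these eigenspaces, with the lowest one omitted.
By the strong maximum principle and unique continuation, each $\phi$ in $K$ takes both signs in a coordinate ball about a point of $Z$.
So it is positive on one small closed ball there and negative on another, and the same is true of all functions uniformly close to $\phi$.
The projection argument of Lemma \ref{easy} gives a positive lower bound for $\HH^{n-1}(Z)$ on a neighborhood of $\phi$ in $K$.
By compactness, there is such a bound on all of $K$, which settles the case $\lam < \lam_0$.

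Finally, \eqref{Ar} follows because $\lam \ge 1$ and both exponents are at most $1/2$.
\end{proof}

\begin{Remark}
The boundary condition was used only for the eigenvalues below $\lam_0$.
The rest of the proof takes place in one interior ball, which is why the restrictions in \cite{A} on the dimension and on the shape of the boundary do not appear.
\end{Remark}

\begin{thebibliography}{99}

\bibitem{A} S. Ariturk. \emph{Lower bounds for nodal sets of Dirichlet and Neumann eigenfunctions}. Comm. Math. Phys. 317 (2013), 817--825. arXiv:1110.6885.

\bibitem{CM} T. H. Colding and W. P. Minicozzi, II. \emph{Lower bounds for nodal sets of eigenfunctions}. Comm. Math. Phys. 306 (2011), 777--784.

\bibitem{DF} H. Donnelly and C. Fefferman. \emph{Nodal sets of eigenfunctions: Riemannian manifolds with boundary}. Analysis, et cetera, 251--262, Academic Press, Boston, MA, 1990.

\bibitem{GL} N. Garofalo and F.-H. Lin. \emph{Monotonicity properties of variational integrals, $A_p$ weights and unique continuation}. Indiana Univ. Math. J. 35 (1986), 245--268.

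\bibitem{GT} D. Gilbarg and N. S. Trudinger. \emph{Elliptic partial differential equations of second order}. Classics in Mathematics, Springer, Berlin, 2001.

\bibitem{G} D. Grieser. \emph{$L^p$ bounds for eigenfunctions and spectral projections of the Laplacian near concave boundaries}. Ph.D. thesis, University of California, Los Angeles, 1992.

\bibitem{HaSi} R. Hardt and L. Simon. \emph{Nodal sets for solutions of elliptic equations}. J. Differential Geom. 30 (1989), 505--522.

\bibitem{HS} H. Hezari and C. D. Sogge. \emph{A natural lower bound for the size of nodal sets}. Anal. PDE 5 (2012), 1133--1137.

\bibitem{L1} A. Logunov. \emph{Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure}. Ann. of Math. (2) 187 (2018), 221--239.

\bibitem{L2} A. Logunov. \emph{Nodal sets of Laplace eigenfunctions: proof of Nadirashvili's conjecture and of the lower bound in Yau's conjecture}. Ann. of Math. (2) 187 (2018), 241--262.

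\bibitem{LPS} A. Logunov, Lakshmi Priya M. E., and A. Sartori. \emph{Almost sharp lower bound for the nodal volume of harmonic functions}. arXiv:2303.07165.

\bibitem{LM} A. Logunov and E. Malinnikova. \emph{Lecture notes on quantitative unique continuation for solutions of second order elliptic equations}. arXiv:1903.10619.

\bibitem{S} H. F. Smith. \emph{Sharp $L^2 \to L^q$ bounds on spectral projectors for low regularity metrics}. Math. Res. Lett. 13 (2006), 967--974.

\bibitem{SS} H. F. Smith and C. D. Sogge. \emph{On the critical semilinear wave equation outside convex obstacles}. J. Amer. Math. Soc. 8 (1995), 879--916.

\bibitem{SZ} C. D. Sogge and S. Zelditch. \emph{Lower bounds on the Hausdorff measure of nodal sets}. Math. Res. Lett. 18 (2011), 25--37.

\bibitem{W} Z. Wang. \emph{Sharp lower bounds for the volumes of nodal and positivity sets of harmonic functions}. arXiv:2609.11444, 2026.

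\end{thebibliography}
\end{document}
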